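\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,pifont}
\usepackage[margin=2.5cm]{geometry}
\usepackage{titlesec}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\titleformat{\subsubsection}[runin]{\normalfont\normalsize\bfseries}{\thesubsubsection}{0.5em}{}[.]

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ep}{\varepsilon}

\begin{document}

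\title{Non-periodic equilibrium states of Heisenberg models\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the breaking of translation symmetry in nearest-neighbor spin systems with a non-abelian continuous symmetry. We prove that the classical spin $O(N)$ model on $\Z^d$ has infinitely many extremal Gibbs measures that are not translation invariant, nor even periodic, whenever $d\ge N+3$ and the inverse temperature exceeds an explicit constant. This applies to the classical Heisenberg model in every dimension $d\ge 6$.

We also show that, in the same dimensions, a non-periodic Gibbs measure exists at every temperature at which all translation invariant Gibbs measures have long-range order. Moreover, we construct non-periodic KMS states for the quantum Heisenberg antiferromagnet.
\end{abstract}

\tableofcontents

\section{Introduction}

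The equilibrium states of a lattice spin system need not inherit the translation symmetry of its interaction. The basic example is due to Dobrushin \cite{Dob}, who showed that in the low-temperature Ising model on $\Z^3$ a flat interface between the two pure phases stays at a fixed height in the thermodynamic limit. A short proof, valid in an explicit range of temperatures, was later found by van Beijeren \cite{vB}. In the plane no such state exists \cite{Aiz,Hig}.

For spins with a continuous symmetry, long-range order in dimension $d\ge3$ was established through infrared bounds, by Fr\"ohlich, Simon and Spencer \cite{FSS} for classical models and by Dyson, Lieb and Simon \cite{DLS} for quantum ones. Dobrushin's mechanism, however, is no longer available. Two magnetized phases can be joined by a slow rotation of the spins, and Fr\"ohlich and Pfister \cite{FP} proved that the surface tension vanishes at all temperatures.

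Two substitutes for this mechanism have been proposed. In \cite{FP} it is suggested that, for the XY model in four or more dimensions, a vortex sheet could take the place of the interface. Shlosman and Vignaud \cite{SV}, who introduced a method based on reflection positivity for proving the rigidity of interfaces, conjectured that certain strongly nonlinear interactions with continuous symmetry have rigid order--disorder interfaces at their first-order transition.

Neither proposal concerns the Heisenberg model, or more generally spins in $\Sp^{N-1}$ with $N\ge3$. For these models one is led to a basic question: is there any dimension in which translation symmetry is broken at positive temperature? The homotopy theory of defects \cite{Mer} points to hedgehog singularities, which have codimension $N$. But such a defect is surrounded by massless spin waves, so that the usual contour expansions do not apply, and the abelian duality of the XY model is missing too. To our knowledge, no example was known in any dimension. In this work we answer the question affirmatively for every $N$.

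\paragraph{The spin $O(N)$ model.} Let $N\ge2$. A configuration is a map $\sigma\colon\Z^d\to\Sp^{N-1}$, and the formal Hamiltonian is
\begin{equation}\label{eq:H}
H=-\sum_{\{x,x'\}}\sigma_x\cdot\sigma_{x'},
\end{equation}
where the sum runs over the nearest-neighbor edges of $\Z^d$. The cases $N=2$ and $N=3$ are the XY model and the classical Heisenberg model. We denote by $\G_\beta$ the set of Gibbs measures at inverse temperature $\beta$, the a priori law of each spin being uniform; see \cite{Geo}. A measure, a state or a function is called \emph{periodic} if it is invariant under a group of lattice translations of finite index.

\subsection{Main results}

We assume throughout that $n:=d-N\ge3$, and we write the points of $\Z^d$ as $x=(z,y)\in\Z^N\times\Z^n$. The $y$-directions are called \emph{horizontal}. We set
\begin{equation}\label{eq:G}
\lambda(k):=2\sum_{j=1}^n(1-\cos k_j),\qquad
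G_n:=\int_{[-\pi,\pi]^n}\frac{1}{\lambda(k)}\,\frac{dk}{(2\pi)^n}.
\end{equation}
By Lemma \ref{lem:G}, we have $G_n<0.76/n$ for all $n\ge3$, and $2nG_n\to1$ as $n\to\infty$.

\subsubsection{Breaking of translation symmetry}

Our first result produces a Gibbs measure whose magnetization is nowhere small, and yet surrounds the origin on the vertices of one unit cube.

\begin{teo}[Existence of defect states]\label{thm:main}
Let $N\ge2$, $d\ge N+3$ and $\beta>NG_{d-N}$. Then there exists $\mu\in\G_\beta$, invariant under horizontal translations, whose magnetization $m(z):=\mu(\sigma_{(z,0)})$ has the following properties.
\begin{itemize}
\item[$(i)$] $|m(z)|^2\ge1-NG_{d-N}/\beta$ for every $z\in\Z^N$.
\item[$(ii)$] $0\in\conv\{m(z):z\in\{0,1\}^N\}$.
\item[$(iii)$] There is $C>0$ such that, for every cube $Q\subset\Z^N$ with $R^N$ sites,
\[
\sum_{\{z,z'\}\subset Q}|m(z)-m(z')|^2\le CR^{N-1},
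\]
where the sum runs over the nearest-neighbor edges of $Q$.
\item[$(iv)$] For every $z\in\Z^N$, the averages $R^{-n}\sum_{y\in\{1,\dots,R\}^n}\sigma_{(z,y)}$ converge to $m(z)$ in $L^2(\mu)$ as $R\to\infty$.
\end{itemize}
In particular, $\mu$ is not translation invariant, and it is not periodic.
\end{teo}

By $(iv)$, the profile $m$ can be read off from a typical configuration. It therefore survives in the extremal decomposition of $\mu$.

\begin{cor}\label{cor:extremal}
Under the assumptions of Theorem \ref{thm:main}, the set $\G_\beta$ contains infinitely many non-periodic extremal measures, no two of which are related by a global orthogonal transformation of the spins. In particular, this holds for the classical Heisenberg model whenever $d\ge6$ and $\beta\ge0.76$.
\end{cor}

The constant $NG_{d-N}$ is the threshold for long-range order obtained in \cite{FSS} for the model on $\Z^{d-N}$. In this sense Theorem \ref{thm:main} is an analog in codimension $N$ of van Beijeren's theorem, whose threshold is the critical point of the Ising model on $\Z^{d-1}$. For fixed $N$ and $d\to\infty$, our constant is asymptotic to the mean-field critical value $N/(2d)$.

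\subsubsection{The whole ordered phase}

The construction behind Theorem \ref{thm:main} works at all temperatures, and the bound on $\beta$ only serves to make $(i)$ nontrivial. This bound can be replaced by a qualitative assumption. We say that a measure $\nu$ has \emph{long-range order} if
\[
\limsup_{R\to\infty}\ \nu\bigg(\Big|R^{-d}\sum_{x\in\{1,\dots,R\}^d}\sigma_x\Big|^2\bigg)>0 .
\]

\begin{teo}\label{thm:ordered}
Let $N\ge2$, $d\ge N+3$ and $\beta>0$. If every translation invariant measure in $\G_\beta$ has long-range order, then $\G_\beta$ contains a non-periodic measure.
\end{teo}

For $N=2$ the assumption can be checked by means of the classification of translation invariant states in \cite{FP}. Let $\beta_c$ denote the threshold for spontaneous magnetization.

\begin{cor}\label{cor:XY}
The XY model in dimension $d\ge5$ has a non-periodic Gibbs measure for every $\beta>\beta_c$, with at most countably many exceptions.
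\end{cor}

\subsubsection{The quantum antiferromagnet}

Our last result concerns the spin-$S$ Heisenberg antiferromagnet, with Hamiltonian $H=\sum_{\{x,x'\}}\mathbf S_x\cdot\mathbf S_{x'}$ and $S\in\{\frac12,1,\frac32,\dots\}$. In terms of the staggered spins
\begin{equation}\label{eq:staggered}
\sigma_x:=\ep_x\mathbf S_x,\qquad \ep_x:=(-1)^{x_1+\dots+x_d},
\end{equation}
this Hamiltonian takes the form \eqref{eq:H} with $N=3$. The N\'eel states already have period two, so here the relevant property is non-periodicity.

\begin{teo}\label{thm:quantum}
Let $d\ge6$, and assume that
\begin{equation}\label{eq:kappa}
\kappa:=S(S+1)-\sqrt{\tfrac32\,G_{d-3}\,S(2dS+1)}-\frac{3G_{d-3}}{\beta}>0 .
\end{equation}
Then the spin-$S$ Heisenberg antiferromagnet on $\Z^d$ has a non-periodic $\beta$-KMS state $\omega$. Its staggered magnetization $m(z):=\omega(\sigma_{(z,y)})$ does not depend on $y$, satisfies $|m(z)|^2\ge\kappa$ for every $z\in\Z^3$, and has properties $(ii)$ and $(iii)$ of Theorem \ref{thm:main}.

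Condition \eqref{eq:kappa} holds for all large $\beta$ if $S\ge\frac32$ and $d\ge6$, if $S=1$ and $d\ge8$, or if $S=\frac12$ and $d$ is large enough.
\end{teo}

\subsubsection{Strategy of the proofs}

We never describe the defect at the level of configurations. Instead, we apply a topological obstruction to the \emph{expected} spin. We close the $z$-directions into a torus, reversing the $j$-th spin component across the $j$-th period. Every continuous vector field with this twisted periodicity has a zero, so the magnetization must either become small or turn abruptly somewhere.

To exclude the first option, we regard a whole $z$-slice as a single spin of a model in $n$ dimensions. The infrared bound of \cite{FSS} does not depend on the single-spin distribution. Hence it controls the fluctuations along each horizontal plane, uniformly in the size of the slice and in spite of the twist. The only mode that it misses is the constant one, which records the position of the defect. We freeze this mode with a vanishing magnetic field.

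The individual tools are classical. Gaussian domination comes from \cite{FSS,DLS,FILS}, and reflection positivity was used to localize interfaces in \cite{SV}. Twisted boundary conditions are used to force defects in lattice field theory, see for instance \cite{DKRS}. Averaging over a small field to obtain concentration is a standard device, familiar from spin glasses \cite{GG}. Finally, the principle that surfaces with at least three internal dimensions are rigid is well known for height functions; see \cite{BEF}, and \cite{AGP} for recent work.

\begin{rem}
We do not claim that the bound $d\ge N+3$ is optimal. Our method says nothing for $d\le N+2$, since $G_1=G_2=+\infty$. Moreover, we do not identify the behavior of $m$ at infinity. In particular, we do not prove that the defect in $(ii)$ is the only one.
\end{rem}

\smallskip\noindent
\textbf{Organization of the paper.}

Section \ref{sec:prelim}: we fix a common notation for classical and quantum spins, and we state the infrared bound and the topological obstruction.

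Section \ref{sec:finite}: we localize a defect in finite volume.

Section \ref{sec:classical}: we pass to the limit in the classical case, proving Theorems \ref{thm:main} and \ref{thm:ordered} and their corollaries.

Section \ref{sec:quantum}: we prove Theorem \ref{thm:quantum}.

The Appendix contains a proof of Gaussian domination in the form that we need, and the estimates on $G_n$.

\section{Preliminaries}\label{sec:prelim}

The letter $C$ denotes constants that depend only on $d$ and $N$, and on $S$ in the quantum case. Upper indices $a\in\{1,\dots,N\}$ denote spin components.

\subsection{Finite spin systems}

Let $X$ be a finite set of sites. We treat two cases at once.
\begin{itemize}
\item In the \emph{classical case}, $\A$ is the algebra of continuous complex functions on $(\Sp^{N-1})^X$, and $\Tr$ is the integral with respect to the product of the uniform probability measures. We set $s:=1$.
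\item In the \emph{quantum case}, $N=3$, $\A$ is the algebra of operators on $(\mathbb C^{2S+1})^{\otimes X}$, and $\Tr$ is the trace. Each site carries a sign $\ep_x$, and $\sigma_x:=\ep_x\mathbf S_x$. We set $s:=S$.
\end{itemize}
In both cases $\|\sigma^a_x\|\le s$, spins at different sites commute, and $|\sigma_x|^2:=\sum_a(\sigma_x^a)^2$ is a constant, equal to $1$ or to $S(S+1)$. In the quantum case we also use \emph{time reversal}. This is the antilinear automorphism of $\A$, given by conjugation with an antiunitary operator, that maps every $\mathbf S_x$ to $-\mathbf S_x$. It replaces the trace by its complex conjugate.

\subsection{The Duhamel variance}

Let $H\in\A$ be self-adjoint, and set $Z:=\Tr e^{-\beta H}$ and $\langle A\rangle:=Z^{-1}\Tr(Ae^{-\beta H})$. For self-adjoint $A$, the function $\phi(t):=\log\Tr e^{-\beta H+tA}$ is convex, with $\phi'(0)=\langle A\rangle$ and $|\phi'|\le\|A\|$. Therefore
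\begin{equation}\label{eq:convex}
\langle A\rangle\le\log\frac{\Tr e^{-\beta H+A}}{\Tr e^{-\beta H}},
\qquad
\bigg|\log\frac{\Tr e^{-\beta H+A}}{\Tr e^{-\beta H}}\bigg|\le\|A\| .
\end{equation}
We define $D(A):=\phi''(0)$. This is a nonnegative quadratic form in $A$, which does not change if a constant is added to $A$. In the classical case it is the variance of $A$. In the quantum case it controls the variance through the following weak form of the Falk--Bruch inequality \cite{FB,DLS}.

\begin{lemma}\label{lem:FB}
In the quantum case, let $A$ be self-adjoint and $c(A):=\beta\langle[A,[H,A]]\rangle$. Then $c(A)\ge0$ and
\[
\langle A^2\rangle-\langle A\rangle^2\le D(A)+\tfrac12\sqrt{D(A)\,c(A)} .
\]
\end{lemma}

\begin{proof}
We may assume that $\langle A\rangle=0$. In an orthonormal eigenbasis of $H$, with eigenvalues $E_i$, set
\[
t_{ij}:=\beta(E_i-E_j),\qquad
w_{ij}:=\frac{|A_{ij}|^2}{Z}\int_0^1e^{-\beta(uE_i+(1-u)E_j)}\,du\ge0 .
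\]
Duhamel's formula gives $D(A)=\sum w_{ij}$. A direct computation gives $c(A)=\sum w_{ij}t_{ij}^2$ and $\langle A^2\rangle=\sum w_{ij}\frac{t_{ij}}2\coth\frac{t_{ij}}2$. We conclude by the bound $t\coth t\le1+|t|$ and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Infrared bounds for layered systems}\label{sbs:layered}

Let $V$ be a finite set, let $K\ge4$ be even, and let $\T:=(\Z/K\Z)^n$. We take $X=V\times\T$. In the quantum case we require that $\ep_{(z,y')}=-\ep_{(z,y)}$ whenever $y,y'$ are neighbors. We write
\[
\E(h,g):=\sum_{z\in V}\ \sum_{\{y,y'\}}\big(h_{(z,y)}-h_{(z,y')}\big)\cdot\big(g_{(z,y)}-g_{(z,y')}\big),
\]
where the inner sum runs over the edges of $\T$. We call a Hamiltonian \emph{layered} if it has the form
\begin{equation}\label{eq:layered}
H=\tfrac12\E(\sigma,\sigma)+\sum_{y\in\T}U\big((\sigma_{(z,y)})_{z\in V}\big),
\end{equation}
where $U$ is a real polynomial in the spin components, each monomial of which involves every site at most once. No assumption is made on the signs of the coefficients of $U$.

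The shift $\sigma_{(z,y)}\mapsto\sigma_{(z,y+e_j)}$ extends to an automorphism of $\A$. In the quantum case it is antilinear, being a translation composed with time reversal. In both cases it fixes $H$ and preserves the trace of self-adjoint elements. Hence $\langle\,\cdot\,\rangle$ and $D$ are invariant under this shift on self-adjoint elements.

\begin{prop}[Gaussian domination, \cite{FSS,DLS,FILS}]\label{prop:GD}
If $H$ is layered, then for every $h\colon V\times\T\to\R^N$ there holds
\[
\Tr e^{-\beta H+\beta\E(h,\sigma)}\le e^{\frac\beta2\E(h,h)}\,\Tr e^{-\beta H}.
\]
\end{prop}

Since the freedom in the choice of $U$ is essential for us, we recall the proof in the Appendix. For $f\colon\T\to\R$ and $k\in\frac{2\pi}K\T$, we set
\[
\sigma_z^a(f):=\sum_{y\in\T}f(y)\,\sigma^a_{(z,y)},\qquad
M_z^a:=\sum_{y\in\T}\sigma^a_{(z,y)},\qquad
\hat f(k):=\sum_{y\in\T}f(y)e^{-ik\cdot y}.
\]

\begin{cor}\label{cor:IR}
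If $H$ is layered, then for all $z$, $a$ and $f$ there holds
\[
D\big(\sigma^a_z(f)\big)\le\frac1{\beta K^n}\sum_{k\ne0}\frac{|\hat f(k)|^2}{\lambda(k)}+\frac{\hat f(0)^2}{K^{2n}}\,D(M_z^a).
\]
\end{cor}

\begin{proof}
Write $f=f_0+K^{-n}\hat f(0)$, where $f_0$ has zero mean. By shift invariance, $\sigma_z^a(f_0)$ and $M^a_z$ are orthogonal with respect to $D$. So it suffices to treat $f_0$.

Let $u$ solve $-\Delta u=f_0$, where $\Delta$ is the graph Laplacian of $\T$. Let $h_{(z,y)}:=u(y)e_a$, and let $h$ vanish outside $\{z\}\times\T$. Then
\[
\E(h,\sigma)=\sigma^a_z(f_0),\qquad
\E(h,h)=\frac1{K^n}\sum_{k\ne0}\frac{|\hat f(k)|^2}{\lambda(k)}.
\]
We apply Proposition \ref{prop:GD} to $th$, take logarithms and expand at $t=0$. The first-order term must vanish, and the second-order terms give $\beta^2D(\sigma_z^a(f_0))\le\beta\E(h,h)$.
\end{proof}

\subsection{Twisted periodic vector fields}

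For $j=1,\dots,N$, let $P_j\in O(N)$ be the reflection that changes the sign of the $j$-th coordinate. These reflections commute.

\begin{lemma}\label{lem:top}
Let $L$ be a positive integer, and let $m\colon\Z^N\to\R^N$ satisfy $m(z+Le_j)=P_jm(z)$ for all $z$ and $j$. Then there exists $z_*\in\Z^N$ such that
\[
0\in\conv\big\{m(z_*+z):z\in\{0,1\}^N\big\}.
\]
\end{lemma}

\begin{proof}
The maps $g\colon\R^N\to\R^N$ with $g(z+Le_j)=P_jg(z)$ for all $j$ are the sections of a vector bundle of rank $N$ over the torus $\R^N/L\Z^N$. The parity of the number of zeros of a smooth section that is transverse to the zero section depends only on the bundle (this is the mod $2$ intersection number, see \cite[Chapter~5]{Hir}). The section
\[
g(z)=\big(\cos(\pi z_1/L),\dots,\cos(\pi z_N/L)\big)
\]
has exactly one zero on the torus, and this zero is nondegenerate. Thus every smooth section vanishes somewhere. By uniform approximation, so does every continuous section.

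We apply this to the extension of $m$ that is affine in each variable on every unit cube. It is a continuous section, and its values on a cube are convex combinations of the values of $m$ at the vertices.
\end{proof}

\section{Localization of a defect in finite volume}\label{sec:finite}

\subsection{The twisted system}

Let $L\ge5$ be odd, and set
\[
K:=2L^N,\qquad V:=\{0,\dots,L-1\}^N,\qquad \T:=(\Z/K\Z)^n .
\]
We consider the classical or quantum system on $V\times\T$, with the signs $\ep_x$ of \eqref{eq:staggered}. Given a field $b\colon V\to\R^N$, we extend $\sigma$ to $\Z^d$ and $b$ to $\Z^N$ by
\begin{equation}\label{eq:twist}
\sigma_{(z+Le_j,y)}=P_j\sigma_{(z,y)},\qquad
\sigma_{(z,y+Ke_i)}=\sigma_{(z,y)},\qquad
b_{z+Le_j}=P_jb_z .
\end{equation}
The quantities $\sigma_x\cdot\sigma_{x+e_i}$ and $b_z\cdot\sigma_{(z,y)}$ are then invariant under $L\Z^N\times K\Z^n$. Hence the Hamiltonian
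\[
H_{L,b}:=-\sum_{x=(z,y)\in B}\bigg(\sum_{i=1}^d\sigma_x\cdot\sigma_{x+e_i}+b_z\cdot\sigma_x\bigg)
\]
is the same for every translate $B\subset\Z^d$ of $V\times\{0,\dots,K-1\}^n$. We call such a translate a \emph{fundamental box}. Since $|\sigma_x|^2$ is constant, $H_{L,b}$ is layered: the polynomial $U$ collects the edges in the $z$-directions, the field and a constant.

It is important that the twist is locally invisible. In the classical case, the spins in any fundamental box are a priori independent and uniform, because the $P_j$ are orthogonal. In the quantum case, set $\mathbf S_x:=\ep_x\sigma_x$ for all $x\in\Z^d$. Since $L$ is odd,
\[
\mathbf S_{(z+Le_j,y)}=-P_j\,\mathbf S_{(z,y)},\qquad\text{and}\qquad -P_j\in SO(3).
\]
Rotations of a spin are implemented by unitary operators. Thus, for every fundamental box $B$, the family $(\mathbf S_x)_{x\in B}$ is unitarily equivalent to the standard family of spin operators on $(\mathbb C^{2S+1})^{\otimes B}$.

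\subsection{Estimates that are uniform in the volume}

The next proposition is the core of the paper. It holds at every temperature, in both the classical and the quantum case.

\begin{prop}\label{prop:finite}
Let $\beta>0$. There exists a field $b$, with all components in $[-1/L,1/L]$, such that the Gibbs state of $H_{L,b}$ and its magnetization $m_L(z):=\langle\sigma_{(z,y)}\rangle$ have the following properties.
\begin{itemize}
\item[$(a)$] For every $z\in\Z^N$ and every $f\colon\T\to\R$,
\[
\sum_{a=1}^ND\big(\sigma_z^a(f)\big)\le\frac N\beta\bigg(\frac1{K^n}\sum_{k\ne0}\frac{|\hat f(k)|^2}{\lambda(k)}+\frac sL\,\hat f(0)^2\bigg).
\]
\item[$(b)$] There is $z_L\in\Z^N$ such that $0\in\conv\{m_L(z_L+z):z\in\{0,1\}^N\}$.
\item[$(c)$] If $R$ is even and $4\le R<L$, then for every cube $Q\subset\Z^N$ with $R^N$ sites,
\[
\sum_{\{z,z'\}\subset Q}|m_L(z)-m_L(z')|^2\le CR^{N-1}.
\]
\end{itemize}
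\end{prop}

\begin{proof}
By shift invariance, $m_L$ does not depend on $y$. We prove the three properties in turn.

\medskip
\noindent\ding{182} (Choice of the field) We have $H_{L,b}=H_{L,0}-\sum_{z\in V}\sum_ab_z^aM_z^a$. Writing $\langle\,\cdot\,\rangle_b$ and $D_b$ to display the dependence on the field, we get
\[
\frac{\partial}{\partial b_z^a}\langle M^a_z\rangle_b=\beta D_b(M_z^a),
\qquad |\langle M_z^a\rangle_b|\le sK^n .
\]
Integrating first in the variable $b^a_z$, we see that the average of $\beta D_b(M_z^a)$ over $b\in[-1/L,1/L]^{NL^N}$ is at most $sLK^n$. We now sum over the $NL^N$ pairs $(z,a)$. It follows that there is one field $b$ in this cube such that
\[
\sum_{z\in V}\sum_{a=1}^ND_b(M^a_z)\le\frac{NsL^{N+1}K^n}{\beta}\le\frac{Ns}{\beta L}\,K^{2n},
\]
where we used that $K^n\ge L^{3N}\ge L^{N+2}$. We fix this $b$. For $z\in V$, property $(a)$ now follows from Corollary \ref{cor:IR}. It extends to all $z\in\Z^N$, because \eqref{eq:twist} only changes the signs of the components.

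\medskip
\noindent\ding{183} (Topology) Taking expectations in \eqref{eq:twist}, we find that $m_L(z+Le_j)=P_jm_L(z)$. Hence $(b)$ follows from Lemma \ref{lem:top}.

\medskip
\noindent\ding{184} (Comparison with a periodic box) Let $\Lambda:=Q\times\{1,\dots,R\}^n$, which is contained in a fundamental box. We identify $\Lambda$ with $(\Z/R\Z)^d$, and we denote by $H_\Lambda$ the Hamiltonian \eqref{eq:H} of this torus, with no twist and no field. Then
\[
H_{L,b}=H_\Lambda+H'+W,\qquad \|W\|\le C\big(R^{d-1}+R^d/L\big)\le CR^{d-1}.
\]
Here $H'$ involves only the spins of the fundamental box that lie outside $\Lambda$. The term $W$ accounts for the edges leaving $\Lambda$, the edges that close $\Lambda$ into a torus, and the field in $\Lambda$.

Since $R$ is even, $H_\Lambda$ is layered in the sense of Section \ref{sbs:layered}, with $V$ reduced to a point and with $(d,R)$ in place of $(n,K)$. Let $\E_\Lambda$ be the corresponding Dirichlet form. We set $h_{(z,y)}:=m_L(z)$ on $\Lambda$ and $A:=\E_\Lambda(h,\sigma)$, so that $\langle A\rangle=\E_\Lambda(h,h)$. We use the first inequality in \eqref{eq:convex}, and then we remove $W$ from both traces by the second one. After this the contribution of $H'$ factors out and cancels. By Proposition \ref{prop:GD} we obtain
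\[
\beta\,\E_\Lambda(h,h)
\le2\beta\|W\|+\log\frac{\Tr e^{-\beta H_\Lambda+\beta A}}{\Tr e^{-\beta H_\Lambda}}
\le2\beta\|W\|+\frac\beta2\,\E_\Lambda(h,h).
\]
Thus $\E_\Lambda(h,h)\le CR^{d-1}$. Every edge of $Q$ appears $R^n$ times in $\E_\Lambda(h,h)$, and $(c)$ follows.
\end{proof}

We will apply $(a)$ to a fixed, finitely supported function $f\colon\Z^n\to\R$, regarded as a function on $\T$ for large $L$. Since $\lambda(k)\ge4|k|^2/\pi^2$ on $[-\pi,\pi]^n$ and $n\ge3$, the momenta with $0<|k|\le\delta$ contribute $O(\delta^{n-2})$ to the Riemann sum in $(a)$, uniformly in $K$. Consequently
\begin{equation}\label{eq:limitIR}
\limsup_{L\to\infty}\ \sup_{z\in\Z^N}\ \sum_{a=1}^ND\big(\sigma^a_z(f)\big)
\le\frac N\beta\int_{[-\pi,\pi]^n}\frac{|\hat f(k)|^2}{\lambda(k)}\,\frac{dk}{(2\pi)^n}.
\end{equation}
The supremum over $z$ is what allows us to center the thermodynamic limit at the defect.

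\section{The classical models}\label{sec:classical}

\subsection{The thermodynamic limit}

\begin{prop}\label{prop:limit}
Let $N\ge2$, $d\ge N+3$ and $\beta>0$. Then there exists $\mu\in\G_\beta$, invariant under horizontal translations, that satisfies $(i)$--$(iv)$ of Theorem \ref{thm:main}. Moreover, the convergence in $(iv)$ is uniform in $z$.
\end{prop}

\begin{proof}
Let $\mu_L$ be the law of the configuration $(\sigma_{(z_L+z,y)})_{(z,y)\in\Z^d}$ in the Gibbs state of Proposition \ref{prop:finite}. By compactness, a subsequence of $\mu_L$ converges weakly to a probability measure $\mu$, which is invariant under horizontal translations.

We check that $\mu\in\G_\beta$. Let $\Lambda\subset\Z^d$ be finite, let $\gamma_\Lambda$ be the Gibbs kernel of \eqref{eq:H} in $\Lambda$, and let $F$ be a continuous function of finitely many spins. For large $L$, these spins, the set $\Lambda$ and its neighbors all lie in one fundamental box. Hence $\mu_L(F)=\mu_L(\gamma_{\Lambda}^LF)$, where $\gamma^L_\Lambda$ is the Gibbs kernel in $\Lambda$ with an additional field whose components are at most $1/L$ in absolute value. As $L\to\infty$, the functions $\gamma^L_\Lambda F$ converge uniformly to the continuous function $\gamma_\Lambda F$. Therefore $\mu(F)=\mu(\gamma_\Lambda F)$, as required.

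Along the subsequence we have $m_L(z_L+z)\to m(z)$ for every $z$. Thus $(ii)$ and $(iii)$ follow from $(b)$ and $(c)$ of Proposition \ref{prop:finite}, after enlarging the cube if $R$ is odd or smaller than $4$.

Finally, $D$ is the variance in the classical case, so \eqref{eq:limitIR} gives
\begin{equation}\label{eq:variance}
\mu\bigg(\Big|\sum_{y\in\Z^n}f(y)\big(\sigma_{(z,y)}-m(z)\big)\Big|^2\bigg)
\le\frac N\beta\int_{[-\pi,\pi]^n}\frac{|\hat f(k)|^2}{\lambda(k)}\,\frac{dk}{(2\pi)^n}
\end{equation}
for every $z$ and every finitely supported $f$. If $f$ is the indicator function of the origin, this reads $1-|m(z)|^2\le NG_n/\beta$, which is $(i)$. If $f$ is $R^{-n}$ times the indicator function of $\{1,\dots,R\}^n$, then $|\hat f|\le1$, and $\hat f(k)\to0$ as $R\to\infty$ for every $k\ne0$. By dominated convergence the right-hand side of \eqref{eq:variance} tends to zero, and this proves $(iv)$ uniformly in $z$.
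\end{proof}

\subsection{Non-periodicity: proof of Theorem \ref{thm:main} and Corollary \ref{cor:extremal}}

For $m\colon\Z^N\to\R^N$ we set $e_m(z):=\sum_{j=1}^N|m(z+e_j)-m(z)|^2$.

\begin{lemma}\label{lem:periodic}
Assume that $m$ satisfies $(ii)$ and $(iii)$ of Theorem \ref{thm:main}. If $e_m$ is periodic, and in particular if $m$ is periodic, then $m\equiv0$.
\end{lemma}

\begin{proof}
If $e_m$ is periodic and not identically zero, the sum in $(iii)$ grows like $R^N$, which is impossible. Hence $m$ is constant, and the constant is zero by $(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu$ be given by Proposition \ref{prop:limit}. Since $\beta>NG_n$, property $(i)$ shows that $m\not\equiv0$. By Lemma \ref{lem:periodic} the function $m$ is not periodic, and neither is $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:extremal}]
By $(iv)$ and a diagonal argument, there is a sequence $R_i\to\infty$ such that, for $\mu$-almost every configuration,
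\begin{equation}\label{eq:as}
\lim_{i\to\infty}R_i^{-n}\sum_{y\in\{1,\dots,R_i\}^n}\sigma_{(z,y)}=m(z)\qquad\text{for all }z\in\Z^N .
\end{equation}
Every Gibbs measure is a mixture of extremal ones \cite[Theorem~7.26]{Geo}. Hence \eqref{eq:as} holds almost surely for some extremal $\nu\in\G_\beta$.

For $w\in\Z^N$, let $\nu_w$ be the law of $(\sigma_{(z+w,y)})_{(z,y)\in\Z^d}$ under $\nu$. This is an extremal Gibbs measure, under which the limit in \eqref{eq:as} is almost surely $m(\,\cdot+w)$. So $\nu_w$ determines the function $e_m(\,\cdot+w)$, and this function is not affected by a global orthogonal transformation of the spins. By Lemma \ref{lem:periodic}, $e_m$ is not periodic, that is, it has infinitely many distinct translates. It follows that no $\nu_w$ is periodic, and that infinitely many of them are pairwise inequivalent.

The last assertion holds because $3G_{d-3}<0.76$ for $d\ge6$.
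\end{proof}

\subsection{The ordered phase: proof of Theorem \ref{thm:ordered} and Corollary \ref{cor:XY}}

\begin{proof}[Proof of Theorem \ref{thm:ordered}]
Let $\mu$ be given by Proposition \ref{prop:limit}, and suppose that it is periodic. Then $m\equiv0$ by Lemma \ref{lem:periodic}. The average of the spins over any cube of side $R$ in $\Z^d$ is a convex combination of horizontal translates of the averages in $(iv)$. Therefore it tends to zero in $L^2(\mu)$, uniformly in the position of the cube.

Now let $\bar\mu$ be the average of the finitely many translates of $\mu$. This is a translation invariant element of $\G_\beta$ without long-range order, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:XY}]
We use the following theorem of Fr\"ohlich and Pfister \cite{FP}. For the XY model, at every $\beta$ outside a countable set, either there is a unique translation invariant Gibbs measure, or the ergodic translation invariant Gibbs measures form a single orbit under $SO(2)$.

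The spontaneous magnetization is nondecreasing in $\beta$ by Ginibre's inequality \cite{Gin}. Hence for $\beta>\beta_c$ some translation invariant Gibbs measure has nonzero magnetization. If $\beta$ is not exceptional, all ergodic Gibbs measures therefore have magnetization of the same length $m_*>0$. By the ergodic decomposition and Jensen's inequality, every translation invariant $\nu\in\G_\beta$ satisfies
\[
\nu\bigg(\Big|R^{-d}\sum_{x\in\{1,\dots,R\}^d}\sigma_x\Big|^2\bigg)\ge m_*^2\qquad\text{for all }R .
\]
Thus Theorem \ref{thm:ordered} applies.
\end{proof}

\section{The quantum antiferromagnet: proof of Theorem \ref{thm:quantum}}\label{sec:quantum}

We work in the Gibbs state of Proposition \ref{prop:finite}, with $N=3$ and $n=d-3$.

\medskip
\noindent\ding{182} (Lower bound on the magnetization) Fix $x=(z,y)$, and let $\mathbf J$ be the sum of the spins $\mathbf S_{x'}$ over the $2d$ neighbors $x'$ of $x$. The part of $H_{L,b}$ that involves the spin at $x$ is $\mathbf S_x\cdot(\mathbf J-\ep_xb_z)$. Since $\sum_a[\mathbf S^a_x,[\mathbf S^a_x,\mathbf S_x]]=2\mathbf S_x$, we get
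\[
\sum_{a=1}^3\big[\sigma^a_x,[H_{L,b},\sigma^a_x]\big]=-2\,\mathbf S_x\cdot\mathbf J+2\,b_z\cdot\sigma_x .
\]
We estimate the first term as in \cite{And}. On the subspace where $\mathbf J$ has total spin $J\le2dS$, the total spin of $\mathbf S_x+\mathbf J$ is at least $|J-S|$. Hence, on this subspace,
\[
-\mathbf S_x\cdot\mathbf J\le\min\{S,J\}\big(\max\{S,J\}+1\big)\le S(2dS+1).
\]
With the notation of Lemma \ref{lem:FB}, this bound and \eqref{eq:limitIR} give
\[
\sum_{a=1}^3c(\sigma^a_x)\le2\beta S(2dS+1)+o(1),\qquad
\sum_{a=1}^3D(\sigma_x^a)\le\frac{3G_n}\beta+o(1)
\]
as $L\to\infty$, uniformly in $x$. We apply Lemma \ref{lem:FB} to each component, sum over $a$ and use the Cauchy--Schwarz inequality. The result is
\[
S(S+1)-|m_L(z)|^2\le\frac{3G_n}{\beta}+\frac12\sqrt{6\,G_n\,S(2dS+1)}+o(1).
\]
In other words, $|m_L(z)|^2\ge\kappa-o(1)$, uniformly in $z$.

\medskip
\noindent\ding{183} (Thermodynamic limit) Let $A$ be a local observable of the infinite system. For large $L$, we define $\omega_L(A)$ by replacing each $\mathbf S_{(z,y)}$ with the operator $\mathbf S_{(z_L+z,y)}$ of the twisted system, and taking the expectation. This is well defined because the twist is locally invisible. Along a subsequence, the sign $\ep_{(z_L,0)}$ is constant and $\omega_L$ converges on local observables to a state $\omega$.

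A state is $\beta$-KMS if and only if it satisfies the energy--entropy balance inequality
\[
\beta\,\omega\big(A^*[H,A]\big)\ge\omega(A^*A)\log\frac{\omega(A^*A)}{\omega(AA^*)}
\]
for every local $A$; see \cite[Theorems~5.3.15 and~6.2.4]{BR}. The finite-volume Gibbs state satisfies this inequality with $H_{L,b}$ in place of $H$. For fixed $A$ and large $L$, the two commutators differ only by the contribution of the field, which has norm $O(1/L)$. Since $(u,v)\mapsto u\log(u/v)$ is lower semicontinuous, the inequality passes to the limit, and $\omega$ is $\beta$-KMS.

\medskip
\noindent\ding{184} (Conclusion) Up to a global sign, the staggered magnetization $m(z)$ of $\omega$ is the limit of $m_L(z_L+z)$. Hence it does not depend on $y$, it satisfies $|m|^2\ge\kappa>0$, and it has properties $(ii)$ and $(iii)$. If $\omega$ were periodic then $m$ would be periodic, contradicting Lemma \ref{lem:periodic}.

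It remains to discuss \eqref{eq:kappa}. It holds for all large $\beta$ as soon as
\[
3G_{d-3}\Big(d+\frac1{2S}\Big)<(S+1)^2 .
\]
By Lemma \ref{lem:G}, the left-hand side is less than $2.28\,(d+\frac1{2S})/(d-3)$, which decreases in $d$ and in $S$. This quantity is less than $5<25/4$ for $(d,S)=(6,\frac32)$, and less than $4$ for $(d,S)=(8,1)$. For $S=\frac12$, the left-hand side tends to $3/2<9/4$ as $d\to\infty$. This completes the proof. \qed

\appendix
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}
\setcounter{section}{1}
\setcounter{subsection}{0}
\setcounter{teo}{0}
\setcounter{equation}{0}

\subsection{Gaussian domination}

We follow the reflection positivity argument of \cite{DLS,FILS}; see also \cite{Bis} for the classical case.

\begin{proof}[Proof of Proposition \ref{prop:GD}]
Let $H(h)$ be obtained from \eqref{eq:layered} by replacing $\E(\sigma,\sigma)$ with $\E(\sigma-h,\sigma-h)$, and let $Z(h):=\Tr e^{-\beta H(h)}$. Since $H(h)=H-\E(h,\sigma)+\frac12\E(h,h)$, we have to show that $Z(h)\le Z(0)$.

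Let $r$ be a reflection of $\T$ through a pair of opposite coordinate hyperplanes that bisect edges. It exchanges two halves $\T_+$ and $\T_-$. Let $\A_\pm$ be the algebras of the spins in $V\times\T_\pm$. There is an antilinear, multiplicative map $\theta\colon\A_+\to\A_-$ such that
\[
\theta\sigma^a_{(z,y)}=\sigma^a_{(z,ry)},\qquad
\Tr(A\,\theta B)=\Tr_+A\ \overline{\Tr_+B}\quad\text{for }A,B\in\A_+,
\]
where $\Tr_+$ is the trace of $\A_+$. In the classical case, $\theta$ is the reflection composed with complex conjugation. In the quantum case it is the reflection composed with time reversal, and we use that $\ep_{(z,ry)}=-\ep_{(z,y)}$.

Let $g$ and $g'$ be the restrictions to $V\times\T_+$ of $h$ and of its reflection. We expand the squares on the edges that join the two halves. Since $U$ has real coefficients and does not depend on $y$, we obtain
\[
-\beta H(h)=A(g)+\theta A(g')+\sum_iC_i(g)\,\theta C_i(g').
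\]
Here $A(g)\in\A_+$, and the $C_i(g)$ are the elements $\sqrt\beta\,(\sigma^a_{(z,y)}-g^a_{(z,y)})$ with $y\in\T_+$ adjacent to $ry$. By the Lie product formula,
\[
Z(h)=\lim_{p\to\infty}\Tr\bigg[e^{A(g)/p}\,\theta\big(e^{A(g')/p}\big)\Big(1+\frac1p\sum_iC_i(g)\,\theta C_i(g')\Big)\bigg]^p .
\]
The algebras $\A_+$ and $\A_-$ commute. Hence, after expanding the $p$-th power, the trace becomes a finite sum $\sum_wF_w(g)\overline{F_w(g')}$ for suitable complex functions $F_w$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:RP}
Z(h)^2\le Z(h^+)\,Z(h^-),
\end{equation}
where $h^\pm$ is the reflection symmetric map that agrees with $h$ on $V\times\T_\pm$.

The function $Z$ is positive and continuous, it depends only on the horizontal differences of $h$, and it tends to zero when these tend to infinity. So it attains its maximum. Among the maximizers, choose $h$ with the least number $q(h)$ of edges $\{y,y'\}$ of $\T$ such that $h_{(\cdot,y)}\ne h_{(\cdot,y')}$. If $q(h)>0$, take a reflection that bisects one of these edges. By \eqref{eq:RP}, both $h^+$ and $h^-$ are maximizers, while $q(h^+)+q(h^-)<2q(h)$. This contradicts the choice of $h$. Therefore $q(h)=0$, and the maximum is $Z(0)$.
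\end{proof}

\subsection{The constants \texorpdfstring{$G_n$}{Gn}}

\begin{lemma}\label{lem:G}
For every $n\ge3$ there holds $2nG_n\le6G_3<1.52$. Moreover, $2nG_n\to1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $k_1,k_2,\dots$ be independent and uniform on $[-\pi,\pi]$, and let $Y_n:=\frac1n\sum_{j=1}^n(1-\cos k_j)$. Then $2nG_n=\mathbb E[Y_n^{-1}]$. The variable $Y_n$ is the average, over all triples of distinct indices, of variables distributed as $Y_3$. By convexity, $\mathbb E[Y_n^{-p}]\le\mathbb E[Y_3^{-p}]$ for every $p\ge1$.

For $p=1$ the right-hand side is Watson's integral $6G_3=1.5163\ldots$, see \cite{Wat}. It is also finite for $1<p<3/2$, so the variables $Y_n^{-1}$ are uniformly integrable. Since $Y_n\to1$ almost surely, the last assertion follows.
\end{proof}

\end{document}
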